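\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\overline{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Runge approximation for analytic functions on Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lempert's \emph{Runge Approximation Problem} asks whether a holomorphic function on the open unit ball of a complex Banach space $X$ can be approximated by entire functions, uniformly on each smaller concentric ball. The function need not be bounded on such a ball. We prove that the answer is affirmative whenever $X$ is separable and has the bounded approximation property, for every equivalent norm and for functions with values in any Banach space. This settles the problem for all spaces with a Schauder basis, among them $C[0,1]$ and $L_1[0,1]$. Earlier positive results required an unconditional decomposition of the space.

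We deduce an \emph{Oka--Weil theorem} for analytic polyhedra and convex open sets. The method also gives approximation in certain spaces that fail the approximation property.
\end{abstract}
\maketitle

\section*{Introduction}

Runge showed in 1885 that every holomorphic function on a simply connected plane domain is a limit of polynomials, uniformly on compact sets. This theorem, with its extension to several variables by Weil and Oka, is the usual way of passing from local to global solutions in complex analysis. One exhausts the domain by compact sets, solves the problem near each of them, and corrects the solutions by approximation until they converge.

An open subset of an infinite dimensional Banach space has no such exhaustion. Lempert met this obstacle in his work on the $\bar\partial$-equation \cite{Lem99D}, and in \cite{Lem99A} he formulated the \emph{Runge Approximation Problem}: given a holomorphic function $f$ on the open unit ball $B_X$ of a Banach space $X$, and given $0<r<1$ and $\eps>0$, is there an entire function $g$ with $|f-g|<\eps$ on $rB_X$? If $f$ is bounded on $B_X$, a Taylor polynomial will do. The difficulty is that $f$ may be unbounded on $rB_X$. For instance,
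\[
f(x)=\sum_{m\ge2}(x_1+2x_m)^m
\]
is holomorphic on $B_{c_0}$, is not entire, and is unbounded on $rB_{c_0}$ for every $r>1/3$. An approximating function must reproduce all of this unboundedness and still be holomorphic everywhere.

The answer is affirmative for $\ell_1$ (Lempert \cite{Lem99A}) and for $\ell_1$-sums of finite dimensional spaces (Patyi \cite{Pat00}). It is also affirmative, for a suitable equivalent norm, in spaces with an unconditional basis (Lempert \cite{Lem00}; see also Josefson \cite{Jos04}). Meylan \cite{Mey06} obtained approximation for some $r>0$ in every space with an unconditional finite dimensional decomposition. On the other hand, approximation can fail in nonseparable spaces \cite{Lem08}. The subject is surveyed in \cite{Mey14}.

All these positive results rest on unconditionality. As far as we know, approximation had not been established, for any $r>0$, in $C[0,1]$ or in $L_1[0,1]$. These two spaces do not even embed in a space with an unconditional finite dimensional decomposition \cite[Proposition 1.d.1 and Theorem 1.g.5]{LT77}. For spaces with a Schauder basis, Lempert therefore took Runge approximation as a hypothesis in \cite{Lem04}. Patyi later found a route to holomorphic domination and to vanishing theorems that bypasses this hypothesis \cite{Pat11a,Pat11b,Pat15}, but does not decide it.

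Here we prove that Runge approximation holds, for every $r<1$ and every equivalent norm, in each separable Banach space with the bounded approximation property (Theorems \ref{main} and \ref{series}).

Our method resembles a device that Carando, Galicer, Muro and Sevilla-Peris used to study cluster sets \cite[Lemmas 2.3 and 2.4]{CGMS}. They replace $f(x)$ by $f(x+T^{**}z-Tx)$, where $T$ is a finite rank operator supplied by the bounded approximation property. The substitution moves a whole ball into a prescribed weak-star neighborhood of $z$, at a bounded cost in the radius, and the resulting change in $f$ is invisible to the characters over $z$. We also work with such operators, although no statement from \cite{CGMS} is used, and alter the other summand of $x=Tx+(x-Tx)$. The substitution
\[
x\longmapsto Tx+\zeta\,(x-Tx),\qquad |\zeta|\text{ small},
\]
moves the ball into a thin \emph{norm} neighborhood of a compact set. We make it in the $m$-th Taylor polynomial of $f$, keep the powers $\zeta^i$ with $i\le\gamma m$, and then set $\zeta=1$. The discarded terms have high order in $x-Tx$, so they become invisible on compact sets as $T$ tends to the identity. It is essential that $\gamma>0$ can be chosen in terms of the norm of $T$, regardless of its rank. The cost in the radius is removed with Cartan's extension theorem.

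Two further ingredients come from earlier work. Splitting a Taylor series into an entire part and a small part is Lempert's strategy in \cite{Lem99A,Lem00}. Our final step adapts the nested balls argument of \cite{Lem04,Pat11a}, with sets that shrink to a compact set instead of a point.

The paper has three sections. Section \ref{ball} contains the definitions and the statement for functions on the ball. Section \ref{power} proves a Cauchy--Hadamard formula ``modulo entire functions'', from which that statement follows. Section \ref{applications} treats analytic polyhedra, convex sets, and spaces whose identity is approximable by compact operators.

Standard facts on polynomials and holomorphic mappings can be found in \cite{Din99,Muj86}, and those on Banach spaces and approximation properties in \cite{Cas01,LT77}.

\section{The Runge Theorem for $H(B_X)$}\label{ball}

All Banach spaces are complex, and $X\neq\{0\}$. We write $B_X$ and $\cB_X$ for the open and closed unit balls of $X$, and $\D$ for the open unit disk. If $U\subset X$ is open and $Y$ is a Banach space, $H(U;Y)$ is the space of holomorphic mappings from $U$ to $Y$. The elements of $H(X;Y)$ are called \emph{entire}. The continuous $m$-homogeneous polynomials from $X$ to $Y$ form the space $\Pol(^mX;Y)$. We omit $Y$ when $Y=\C$, and we put $\|f\|_A=\sup_{x\in A}\|f(x)\|$.

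A Banach space $X$ is separable and has the \emph{bounded approximation property} if and only if there are finite rank operators $T_n\colon X\to X$ such that
\begin{equation}\label{bap}
T_nx\longrightarrow x\qquad\text{for every }x\in X.
\end{equation}
In that case $\sup_n\|T_n\|<\infty$, and the convergence is uniform on compact sets. The property is unaffected by a change to an equivalent norm.

We say that the \emph{Runge Theorem holds in $X$ for the radius $r$} if, for every Banach space $Y$, every $f\in H(B_X;Y)$ and every $\eps>0$, there is $g\in H(X;Y)$ with
\[
\|f-g\|_{rB_X}<\eps .
\]
Our answer to the Runge Approximation Problem is the following.

\begin{theorem}\label{main}
Let $X$ be a separable Banach space with the bounded approximation property. Then the Runge Theorem holds in $X$ for every radius $0<r<1$.
\end{theorem}

It will follow from Theorem \ref{series}, which deals with power series, and Proposition \ref{bridge}, which translates between series and functions.

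Separability cannot be dropped; compare \cite{Lem08}. The space $\ell_\infty$ has the bounded approximation property. Give it the equivalent norm
\[
\max\Big\{\tfrac14\|x\|_\infty,\ \limsup_n|x_n|\Big\}.
\]
The series $f(x)=\sum_nx_n^n$ converges locally uniformly on the new open unit ball. The vectors $2e_n$ have norm $1/2$, and $f(2e_n)=2^n$. By a theorem of Dineen \cite{Din71}, every entire function on $\ell_\infty$ is bounded on the unit vectors $e_n$, and hence on the vectors $2e_n$. So approximation fails for $r>1/2$.

\medskip

Hypothesis 1.5 of \cite{Lem04} is the assertion that the Runge Theorem holds for some radius $\mu>0$. The partial sum projections of a Schauder basis satisfy \eqref{bap}, so Theorem \ref{main} gives:

\begin{corollary}\label{basis}
Lempert's hypothesis holds, with any $\mu<1$, in every Banach space with a Schauder basis. In particular, it holds in $C[0,1]$ and in $L_1[0,1]$.
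\end{corollary}

Thus the hypothesis may be deleted from the theorem of \cite{Lem04} on holomorphic domination in pseudoconvex open subsets of such spaces. That consequence is not new, since Patyi reached it by other means \cite{Pat11b,Pat15}.

\section{The Runge Theorem for power series}\label{power}

Fix Banach spaces $X$ and $Y$. By a \emph{series} we mean a sequence $\bP=(P_m)_{m\ge1}$ with $P_m\in\Pol(^mX;Y)$. No convergence is assumed. For a nonempty bounded set $A\subset X$ put
\[
\rho_A(\bP)=\limsup_{m\to\infty}\|P_m\|_A^{1/m}\in[0,\infty].
\]
This quantity increases with $A$ and does not change when $A$ is replaced by its closure. Moreover
\[
\rho_{tA}(\bP)=t\rho_A(\bP)\quad(t>0),\qquad \rho_A(\bP+\bQ)\le\max\{\rho_A(\bP),\rho_A(\bQ)\}.
\]

We call a series $\bQ$ \emph{entire} if $\rho_K(\bQ)=0$ for every compact set $K\subset X$. Then $\sum_mQ_m$ converges uniformly on compact sets, so its sum belongs to $H(X;Y)$. Conversely, the Taylor series at $0$ of an entire mapping is entire, by Cauchy's inequalities. Entire series form a vector space. We define
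\begin{align*}
\theta_A(\bP)&=\inf\{\rho_A(\bP-\bQ)\,:\,\bQ\text{ is entire}\},\\
\kappa(\bP)&=\sup\{\rho_K(\bP)\,:\,K\subset\cB_X\text{ is compact}\}.
\end{align*}
Clearly $\theta_A(\bP)\le\rho_A(\bP)$ and $\theta_{tA}(\bP)=t\theta_A(\bP)$. Neither $\rho_A$ nor $\theta_A$ depends on the choice of an equivalent norm on $X$.

The number $1/\rho_{B_X}(\bP)$ is the radius of uniform convergence of the series. It may be much smaller than $1/\kappa(\bP)$, the radius of uniform convergence on compact sets. The theorem below says that entire series account for the whole gap.

\begin{theorem}\label{series}
Let $X$ be a separable Banach space with the bounded approximation property and let $Y$ be a Banach space. Then
\[
\theta_{B_X}(\bP)=\kappa(\bP)\qquad\text{for every series }\bP.
\]
\end{theorem}

The proof uses three lemmas. The first is a routine consequence of Cartan's extension theorem \cite[Theorem 7.4.8]{Hor90}, which says that a holomorphic function on a closed complex submanifold of a Stein manifold extends holomorphically to the whole manifold.

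\begin{lemma}\label{extension}
Let $E$ be a finite dimensional subspace of $X$ and let $\delta>0$. There are a constant $C$ and linear maps $L_m\colon\Pol(^mE;Y)\to\Pol(^mX;Y)$, $m\ge0$, such that
\[
(L_mP)|_E=P\qquad\text{and}\qquad\|L_mP\|_{B_X}\le C(1+\delta)^m\|P\|_{B_E}
\]
for all $m$ and all $P\in\Pol(^mE;Y)$.
\end{lemma}

\begin{proof}
We may assume $E\ne\{0\}$. Let $b=(1+\delta)^{1/3}$. By the Hahn--Banach theorem and the compactness of the sphere of $E$, there are $x_1^*,\dots,x_N^*\in\cB_{X^*}$ with $\|u\|\le b\max_i|x_i^*(u)|$ for $u\in E$. The operator $q=(x_1^*,\dots,x_N^*)\colon X\to\C^N$ is injective on $E$ and maps $B_X$ into $\D^N$. Put $\Delta=b\D^N$ and $\Delta_0=\Delta\cap q(E)$.

By Cartan's theorem, the restriction map $H(\Delta)\to H(\Delta_0)$ is onto. Both are Fr\'echet spaces, so the map is open. Since $\overline{\D}{}^N$ is a compact subset of $\Delta$, there is a constant $C_0$ such that every bounded $\psi\in H(\Delta_0)$ has an extension $\Psi\in H(\Delta)$ with $\|\Psi\|_{\D^N}\le C_0\|\psi\|_{\Delta_0}$.

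Given $p\in\Pol(^mE)$, apply this to $\psi=p\circ(q|_E)^{-1}$, for which $\|\psi\|_{\Delta_0}\le b^{2m}\|p\|_{B_E}$. The $m$-homogeneous Taylor polynomial $\Psi_m$ of $\Psi$ at $0$ still extends $\psi$, and $\|\Psi_m\|_{\D^N}\le\|\Psi\|_{\D^N}$. Hence $\tilde p=\Psi_m\circ q\in\Pol(^mX)$ extends $p$, and
\[
\|\tilde p\|_{B_X}\le C_0b^{2m}\|p\|_{B_E}.
\]

Now take an Auerbach basis $(p_\alpha)$ of $\Pol(^mE)$, so that the $p_\alpha$ and their coordinate functionals $p_\alpha^*$ all have norm one. It has at most $(m+1)^{\dim E}$ elements. Each $P\in\Pol(^mE;Y)$ can be written uniquely as $P=\sum_\alpha p_\alpha y_\alpha$. The vectors $y_\alpha\in Y$ depend linearly on $P$, and
\[
\|y_\alpha\|=\sup_{y^*\in B_{Y^*}}|p_\alpha^*(y^*\circ P)|\le\|P\|_{B_E}.
\]
Define $L_mP=\sum_\alpha\tilde p_\alpha y_\alpha$. This map has norm at most $C_0(m+1)^{\dim E}b^{2m}$, which is at most $Cb^{3m}$ for a suitable $C$.
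\end{proof}

The second lemma carries out the substitution described in the Introduction. Its constant $C$ depends on the operator $T$, but its exponent $\gamma$ depends only on $\delta$ and on a bound for $\|T\|$.

\begin{lemma}\label{splitting}
Let $0<\delta<1$ and $\lambda\ge1$, and define $\gamma>0$ by
\[
\Big(\frac{1+\lambda}{\delta}\Big)^{\gamma}=1+\delta.
\]
Let $T$ be an operator on $X$ with $\|T\|\le\lambda$ whose range lies in a finite dimensional subspace $E$, and put $A=\cB_E+\delta B_X$. There are a constant $C$ and linear maps $S_m\colon\Pol(^mX;Y)\to\Pol(^mX;Y)$, $m\ge1$, with the following properties.
\begin{itemize}
\item[$i)$] For every $P\in\Pol(^mX;Y)$ we have $\|S_mP\|_{B_X}\le C(1+\delta)^{4m}\|P\|_A$.
\item[$ii)$] If $0<t\le1$, $x\in\cB_X$ and $\|x-Tx\|\le t\delta$, then for every $P\in\Pol(^mX;Y)$,
\[
\|P(x)-S_mP(x)\|\le C(1+\delta)^{4m}\,t^{\gamma m}\,\|P\|_A .
\]
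\item[$iii)$] If $(Q_m)_m$ is entire, then so is $(S_mQ_m)_m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L_k$, $k\ge0$, be the maps given by Lemma \ref{extension} for $E$ and $\delta$, and let $C_1$ be their constant. For $P\in\Pol(^mX;Y)$ write
\[
P(u+v)=\sum_{j=0}^mP^{[j]}(u,v),
\]
where $P^{[j]}$ is homogeneous of degree $m-j$ in $u$ and of degree $j$ in $v$. Extend each term from $E$ to $X$ in its first variable:
\[
\Gamma(y,v)=\sum_{j=0}^mL_{m-j}\big(P^{[j]}(\,\cdot\,,v)|_E\big)(y),\qquad y,v\in X.
\]
Since each $L_{m-j}$ is linear and bounded, $\Gamma$ is a continuous $m$-homogeneous polynomial on $X\times X$. It depends linearly on $P$, and
\begin{equation}\label{restriction}
\Gamma(u,v)=P(u+v)\qquad\text{for }u\in E,\ v\in X.
\end{equation}
By Cauchy's inequalities, $\|P^{[j]}(u,v)\|\le\max_{|\zeta|=1}\|P(u+\zeta v)\|$. Therefore, if $s\ge1$ and $\|y\|\le s$,
\begin{equation}\label{gamma}
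\|\Gamma(y,v)\|\le C_1(m+1)\big((1+\delta)s\big)^m\,\|P\|_{\cB_E+\overline{\D}v}.
\end{equation}

Define $\Phi_0,\dots,\Phi_m\in\Pol(^mX;Y)$ by the expansion
\begin{equation}\label{expansion}
\Gamma\big(x-\zeta(x-Tx),\ \zeta(x-Tx)\big)=\sum_{i=0}^m\Phi_i(x)\,\zeta^i,\qquad x\in X,\ \zeta\in\C.
\end{equation}
At $\zeta=1$ the left side is $\Gamma(Tx,x-Tx)$, which equals $P(x)$ by \eqref{restriction}. Hence $P=\sum_{i=0}^m\Phi_i$. We set
\[
S_mP=\sum_{0\le i\le\gamma m}\Phi_i,\qquad\text{so that}\qquad P-S_mP=\sum_{\gamma m<i\le m}\Phi_i .
\]

Suppose that $x\in\cB_X$, $w>0$ and $\|x-Tx\|\le w\delta$. If $|\zeta|=1/w$, the vector $v=\zeta(x-Tx)$ satisfies $\|v\|\le\delta$ and $\|x-v\|\le1+\delta$. In particular $\cB_E+\overline{\D}v\subset\overline A$. We apply \eqref{gamma} with $s=1+\delta$, and then Cauchy's inequalities in \eqref{expansion}, to get
\begin{equation}\label{coefficients}
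\|\Phi_i(x)\|\le C_1(m+1)(1+\delta)^{2m}\,w^i\,\|P\|_A,\qquad 0\le i\le m.
\end{equation}
Choose $C$ so that $C_1(m+1)^2\le C(1+\delta)^m$ for all $m$.

The value $w=(1+\lambda)/\delta$ is admissible for every $x\in\cB_X$, and it satisfies $w^i\le(1+\delta)^m$ when $i\le\gamma m$. Summing \eqref{coefficients} over these $i$ gives $i)$. For $ii)$, take $w=t$ and sum over $i>\gamma m$.

For $iii)$ it is enough, by homogeneity, to consider a compact set $K\subset\cB_X$. The set
\[
K'=\cB_E+\{\zeta(x-Tx)\,:\,x\in K,\ |\zeta|\le1\}
\]
is compact. We use \eqref{expansion} on the circle $|\zeta|=1$ and \eqref{gamma} with $s=2+\lambda$, and obtain
\[
\|S_mP\|_K\le C_1(m+1)^2(4+2\lambda)^m\|P\|_{K'}.
\]
So $\rho_{K'}\big((Q_m)_m\big)=0$ implies $\rho_K\big((S_mQ_m)_m\big)=0$.
\end{proof}

The third lemma is a Mittag-Leffler argument. It glues infinitely many entire corrections into a single one. Simply letting the correction vary with the degree would not work, because a diagonal of entire series need not be entire.

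\begin{lemma}\label{gluing}
Let $D$ and $A_1\subset A_2\subset\cdots$ be nonempty bounded subsets of $X$, and let $a>0$. Suppose there are constants $C_n$ and linear maps $S_m^n\colon\Pol(^mX;Y)\to\Pol(^mX;Y)$, $m,n\ge1$, such that:
\begin{itemize}
\item[$a)$] $\|S_m^nP\|_D\le C_na^m\|P\|_{A_n}$ for all $m$, $n$ and $P$;
\item[$b)$] for each compact set $K\subset X$ and each $\eta>0$ there is $n_0$ such that
\[
\|P-S_m^nP\|_K\le C_n\eta^m\|P\|_{A_n}\qquad\text{for all }n\ge n_0\text{ and all }m\text{ and }P;
\]
\item[$c)$] for each $n$, the series $(S_m^nQ_m)_m$ is entire whenever $(Q_m)_m$ is.
\end{itemize}
Then $\theta_D(\bP)\le a\sup_n\theta_{A_n}(\bP)$ for every series $\bP$.
\end{lemma}

\begin{proof}
We may assume that the supremum is finite. Let $c$ be any larger number. For each $n$ choose an entire series $\bQ^n$ such that $\bR^n=\bP-\bQ^n$ satisfies $\rho_{A_n}(\bR^n)<c$. The series
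\[
\bH^n=\bQ^{n+1}-\bQ^n=\bR^n-\bR^{n+1}
\]
are entire. Choose integers $1\le m_1<m_2<\cdots$ such that $m_n\ge C_n$ and $\|R_m^n\|_{A_n}\le c^m$ for all $m\ge m_n$. For $m\ge m_1$, let $N=N(m)$ be the largest $n$ with $m_n\le m$. Then $N(m)\le m$ and $N(m)\to\infty$. Since $A_n\subset A_{n+1}$, we have
\begin{equation}\label{bounds}
C_n\le m\ \ (n\le N),\qquad\|H_m^n\|_{A_n}\le2c^m\ \ (n<N),\qquad\|R_m^N\|_{A_N}\le c^m.
\end{equation}

We start from the telescoping identity
\[
P_m=Q_m^1+\sum_{n<N}H_m^n+R_m^N
\]
and split each term after the first with its own operator. This gives $P_m=Q_m+R_m$, where
\begin{align*}
R_m&=\sum_{n<N}S_m^nH_m^n+S_m^NR_m^N,\\
Q_m&=Q_m^1+\sum_{n<N}\big(H_m^n-S_m^nH_m^n\big)+\big(R_m^N-S_m^NR_m^N\big).
\end{align*}
For $m<m_1$ put $R_m=0$ and $Q_m=P_m$. By $a)$ and \eqref{bounds}, $\|R_m\|_D\le2m^2(ac)^m$. Hence $\rho_D(\bP-\bQ)\le ac$.

It remains to see that $\bQ$ is entire. Take a compact set $K$ and $\eta>0$, and let $n_0$ be given by $b)$. By $c)$, the polynomials
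\[
\widetilde Q_m=Q_m^1+\sum_{n<n_0}\big(H_m^n-S_m^nH_m^n\big)
\]
form an entire series, as the number of summands is fixed. For $m\ge m_{n_0}$ we have $N\ge n_0$, and then $b)$ and \eqref{bounds} give
\[
\|Q_m-\widetilde Q_m\|_K\le2m^2(\eta c)^m.
\]
Thus $\rho_K(\bQ)\le\eta c$. The series $\bQ$ does not depend on $\eta$, so $\rho_K(\bQ)=0$. We conclude that $\theta_D(\bP)\le ac$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{series}]
If $K\subset\cB_X$ is compact and $\bQ$ is entire, then $\rho_K(\bP)\le\rho_K(\bP-\bQ)\le\rho_{B_X}(\bP-\bQ)$. Hence $\kappa(\bP)\le\theta_{B_X}(\bP)$.

For the reverse inequality, call a set a \emph{body} if it is the open unit ball of an equivalent norm on $X$. We first prove the following.

\smallskip
\emph{Claim. Let $D$ be a body, $0<\delta<1$ and $0<c<\theta_D(\bP)$. Then there are a body $D'\subset D$ and a compact set $K'$ such that}
\[
D'\subset K'+\delta D\qquad\text{and}\qquad\theta_{D'}(\bP)>(1+\delta)^{-5}c .
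\]

To prove the Claim we renorm $X$ so that $D=B_X$. Take finite rank operators $T_n$ satisfying \eqref{bap}, and $\lambda\ge1$ with $\|T_n\|\le\lambda$ for all $n$. Put
\[
E_n=T_1X+\dots+T_nX,\qquad A_n=\cB_{E_n}+\delta B_X.
\]
The sets $A_n$ increase. They are bounded, open and absolutely convex, so they are bodies. Let $S_m^n$ and $C_n$ be given by Lemma \ref{splitting} for $T_n$ and $E_n$. The exponent $\gamma$ is the same for all $n$.

Conditions $a)$ and $c)$ of Lemma \ref{gluing} hold with $a=(1+\delta)^4$. To check $b)$, let $K$ be compact, say $K\subset R\cB_X$ with $R>0$, and let $\eta>0$. Choose $0<t\le1$ with $R(1+\delta)^4t^\gamma\le\eta$. Then choose $n_0$ such that $\|x-T_nx\|\le Rt\delta$ for $x\in K$ and $n\ge n_0$. Lemma \ref{splitting} $ii)$, applied to $x/R$, gives $b)$.

By Lemma \ref{gluing}, there is $n$ with $\theta_{A_n}(\bP)>(1+\delta)^{-4}c$. The sets $D'=(1+\delta)^{-1}A_n$ and $K'=(1+\delta)^{-1}\cB_{E_n}$ satisfy the Claim.

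\smallskip
We return to the original norm. Let $0<c<c_0<\theta_{B_X}(\bP)$, and choose $\delta_s\in(0,1)$ with $\prod_{s\ge1}(1+\delta_s)^5<c_0/c$. Repeated use of the Claim gives bodies $B_X\supset D_1\supset D_2\supset\cdots$ and compact sets $K_s$ such that
\[
D_s\subset K_s+\delta_sB_X,\qquad\rho_{D_s}(\bP)\ge\theta_{D_s}(\bP)>c_0\prod_{j\le s}(1+\delta_j)^{-5}>c .
\]
We can therefore pick integers $k_1<k_2<\cdots$ and points $x_s\in D_s$ with $\|P_{k_s}(x_s)\|>c^{k_s}$. For each $s$, all the points $x_j$ with $j\ge s$ lie in $K_s+\delta_sB_X$. Since $\delta_s\to0$, the set $\{x_s:s\ge1\}$ is totally bounded. Its closure $K$ is a compact subset of $\cB_X$, and $\rho_K(\bP)\ge c$. So $\kappa(\bP)\ge c$ for every $0<c<\theta_{B_X}(\bP)$, and the proof is complete.
\end{proof}

\medskip

We now pass from series to functions. No assumption on $X$ is needed for this.

\begin{proposition}\label{bridge}
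Let $f\in H(B_X;Y)$, let $f(0)+\sum_{m\ge1}P_m$ be its Taylor series at $0$, and let $0<r<1$. Then:
\begin{itemize}
\item[$i)$] $\kappa(\bP)\le1$;
\item[$ii)$] if $r\,\theta_{B_X}(\bP)<1$, then for each $\eps>0$ there is $g\in H(X;Y)$ with $\|f-g\|_{rB_X}<\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
$i)$ Let $K\subset\cB_X$ be compact and $0<s<1$. The mapping $f$ is bounded on the compact set $\{\zeta x:x\in K,\ |\zeta|\le s\}$. Cauchy's inequalities give $\rho_K(\bP)\le1/s$. Now let $s\to1$.

$ii)$ Choose an entire series $\bQ$ with $\rho_{rB_X}(\bP-\bQ)<1$. There is $M$ such that $\sum_{m>M}\|P_m-Q_m\|_{rB_X}<\eps$. The mapping
\[
g=f(0)+\sum_{m\le M}P_m+\sum_{m>M}Q_m
\]
is entire. The Taylor series of $f$ converges to $f$ at every point of $B_X$, so $f-g=\sum_{m>M}(P_m-Q_m)$ there. Hence $\|f-g\|_{rB_X}<\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bP$ be the Taylor series of $f\in H(B_X;Y)$. By Theorem \ref{series} and Proposition \ref{bridge} $i)$, we have $\theta_{B_X}(\bP)\le1$. So Proposition \ref{bridge} $ii)$ applies for every $r<1$.
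\end{proof}

\section{Applications of the Runge Theorem}\label{applications}

We extend Theorem \ref{main} in two directions, first to other domains and then to other spaces.

\subsection{Analytic polyhedra and convex sets}

Oka's method reduces approximation on an analytic polyhedron to approximation on a polydisk, by lifting the polyhedron to a graph. The same reduction is now available in infinite dimensions. Recall that a closed subset $M$ of an open set in a Banach space is a \emph{split submanifold} if, near each of its points, a biholomorphic change of coordinates turns it into an open piece of a complemented subspace. We use the following extension theorem of Patyi \cite[Theorem 1.4(c)]{Pat11a}, which builds on \cite{LP07}.

\smallskip
\emph{Let $V$ be a separable Banach space with the bounded approximation property, let $\Omega\subset V$ be open and convex, and let $M$ be a closed split submanifold of $\Omega$. Then every holomorphic mapping from $M$ to a Banach space $Y$ is the restriction of an element of $H(\Omega;Y)$.}

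\smallskip
The polyhedra in the next theorem may be defined by infinitely many inequalities, as one sees by taking $Z=\ell_\infty$.

\begin{theorem}\label{okaweil}
Let $X$ be a separable Banach space with the bounded approximation property, let $U\subset X$ be open, and let $Y$ and $Z$ be Banach spaces. Let $h\in H(U;Z)$, and suppose that
\[
W=\{x\in U:\|h(x)\|<1\}
\]
is bounded and that $\overline W\subset U$. Then for every $f\in H(W;Y)$, $0<r<1$ and $\eps>0$ there is $g\in H(U;Y)$ such that
\[
\|f(x)-g(x)\|<\eps\qquad\text{whenever }x\in U\text{ and }\|h(x)\|\le r.
\]
\end{theorem}

\begin{proof}
The closed linear span of $h(U)$ is separable, so it embeds isometrically in $C[0,1]$. We may thus assume that $Z=C[0,1]$. Choose $R>0$ with $W\subset rRB_X$, and let $V=X\times Z$ with the norm $\max\{\|x\|/R,\|z\|\}$. This space is separable and has the bounded approximation property. It contains the graph
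\[
M=\{(x,h(x)):x\in W\}\subset B_V .
\]

The set $M$ is closed in $B_V$. Indeed, suppose that $x_n\in W$ and $(x_n,h(x_n))\to(x,z)\in B_V$. Then $x\in\overline W\subset U$, so $h(x)=z$, and $x\in W$ because $\|z\|<1$. Also, $M$ is a split submanifold, because $(x,z)\mapsto(x,z-h(x))$ is a biholomorphism of $W\times Z$ that takes $M$ onto $W\times\{0\}$.

By Patyi's theorem there is $F\in H(B_V;Y)$ with $F(x,h(x))=f(x)$ for $x\in W$. By Theorem \ref{main} there is $G\in H(V;Y)$ with $\|F-G\|_{rB_V}<\eps$. By continuity, the same bound holds on $r\cB_V$. If $x\in U$ and $\|h(x)\|\le r$, then $(x,h(x))\in r\cB_V$. So $g(x)=G(x,h(x))$ has the required property.
\end{proof}

\begin{corollary}\label{convex}
Let $X$ be a separable Banach space with the bounded approximation property, and let $\Omega\subset X$ be open and convex. Let $A\subset\Omega$ be a bounded set at positive distance from $X\setminus\Omega$. Then every $f\in H(\Omega;Y)$ is a uniform limit on $A$ of entire mappings.
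\end{corollary}

\begin{proof}
After intersecting $\Omega$ with a large ball, we may assume that it is bounded. Let $\Sigma$ be the unit sphere of $X^*$. The function $\sigma(x^*)=\sup_{x\in\Omega}\operatorname{Re}x^*(x)$ is bounded on $\Sigma$. Define $h\colon X\to\ell_\infty(\Sigma)$ by
\[
h(x)=\big(e^{x^*(x)-\sigma(x^*)}\big)_{x^*\in\Sigma}.
\]
This is the exponential of a continuous affine map into a Banach algebra, so it is entire.

If $x+dB_X\subset\Omega$ with $d>0$, then $\operatorname{Re}x^*(x)\le\sigma(x^*)-d$ for all $x^*\in\Sigma$, and hence $\|h(x)\|\le e^{-d}$. If $x\notin\Omega$, the Hahn--Banach theorem gives $\|h(x)\|\ge1$. Thus $\Omega=\{x\in X:\|h(x)\|<1\}$ and $\|h\|_A<1$. Apply Theorem \ref{okaweil} with $U=X$.
\end{proof}

\subsection{Approximation by compact operators}

In Lemma \ref{splitting}, the rank of $T$ had to be finite so that we could use Lemma \ref{extension} and avoid a loss in the radius. If we accept that loss, compact operators are enough. By a theorem of Willis \cite{Wil92}, there are separable spaces that satisfy the hypothesis below and fail the approximation property. Hence the approximation property is not necessary for Lempert's hypothesis.

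\begin{theorem}\label{compact}
Let $X$ be a Banach space, and suppose there are compact operators $T_n$ on $X$ with $\|T_n\|\le\lambda$ and $T_nx\to x$ for every $x\in X$. Then the Runge Theorem holds in $X$ for every radius $0<r<1/\lambda$.
\end{theorem}

\begin{proof}
Note that $\lambda\ge1$. By Proposition \ref{bridge}, it suffices to prove that $\theta_{B_X}(\bP)\le\lambda\kappa(\bP)$ for every series $\bP$.

Let $D=K_*+\tau B_X$, where $K_*$ is a compact set containing $0$ and $\tau>0$, and let $0<\delta<1$. After discarding finitely many of the $T_n$, we may assume that $\|x-T_nx\|\le\tau\delta/2$ for all $x\in K_*$ and all $n$. Let $J_n$ be the closure of $T_1(B_X)\cup\dots\cup T_n(B_X)$. It is a compact subset of $\lambda\cB_X$ containing $0$. Put
\[
A_n=K_*+\tau J_n+\tau\delta B_X,\qquad w=\frac{2(2+\lambda)}{\delta},
\]
and define $\gamma>0$ by $w^\gamma=1+\delta$. For $P\in\Pol(^mX;Y)$ write
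\begin{equation}\label{compactexp}
P\big(T_nx+\zeta(x-T_nx)\big)=\sum_{i=0}^m\Phi_i(x)\zeta^i,\qquad S_m^nP=\sum_{0\le i\le\gamma m}\Phi_i .
\end{equation}
As before, $P=\sum_{i=0}^m\Phi_i$. We check the hypotheses of Lemma \ref{gluing}, applying Cauchy's inequalities to \eqref{compactexp} on three different circles.

If $x\in D$, then $T_nx\in K_*+\tau J_n+\frac{\tau\delta}{2}\cB_X$ and $\|x-T_nx\|<\tau(2+\lambda)$. So for $|\zeta|=1/w$ the argument of $P$ in \eqref{compactexp} lies in $A_n$, and
\[
\|S_m^nP\|_D\le(m+1)(1+\delta)^m\|P\|_{A_n}.
\]
This gives $a)$ with $a=(1+\delta)^2$ and a constant $C_n\ge1$.

Next, let $K\subset R\cB_X$ be compact, where $R>0$, and let $0<t\le1$. For all large $n$ we have $\|x-T_nx\|\le tR$ on $K$. Then, for $x\in K$ and $|\zeta|=1/t$, the argument of $P$ has norm at most $(1+\lambda)R$. Since $\tau\delta B_X\subset A_n$ and $m+1\le2^m$, we get
\[
\|P-S_m^nP\|_K\le\Big(\frac{2(1+\lambda)R}{\tau\delta}\,t^\gamma\Big)^m\|P\|_{A_n}.
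\]
As $t$ is arbitrary, $b)$ follows.

Finally, if $K$ is compact, so is $K'=\{T_nx+\zeta(x-T_nx):x\in K,\ |\zeta|=1\}$, and $\|S_m^nP\|_K\le(m+1)\|P\|_{K'}$. This gives $c)$. Lemma \ref{gluing} now yields
\begin{equation}\label{step}
\theta_{K_*+\tau B_X}(\bP)\le(1+\delta)^2\sup_n\theta_{(K_*+\tau J_n)+\tau\delta B_X}(\bP).
\end{equation}

Let $0<c<c_0<\theta_{B_X}(\bP)$ and $0<\beta<1$. Choose $\delta_s\in(0,\beta]$ with $\prod_{s\ge1}(1+\delta_s)^2<c_0/c$. Start from $K_0=\{0\}$ and $\tau_0=1$, and apply \eqref{step} repeatedly. We obtain sets $D_s=K_s+\tau_sB_X$, with $K_s$ compact, such that
\[
\tau_s=\delta_s\tau_{s-1},\qquad0\in K_s\subset K_{s-1}+\lambda\tau_{s-1}\cB_X,\qquad\theta_{D_s}(\bP)>c .
\]
Summing a geometric series, we see that
\[
D_j\subset K_s+\frac{\lambda\tau_s}{1-\beta}\,\cB_X\qquad\text{for }j\ge s\ge0 .
\]
Pick integers $k_1<k_2<\cdots$ and points $x_s\in D_s$ with $\|P_{k_s}(x_s)\|>c^{k_s}$. Since $\tau_s\to0$, the last inclusion shows that these points form a relatively compact subset of $\frac{\lambda}{1-\beta}\cB_X$. Hence $c\le\frac{\lambda}{1-\beta}\kappa(\bP)$. Let $\beta\to0$ and $c\to\theta_{B_X}(\bP)$.
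\end{proof}

When $\lambda=1$, Theorem \ref{compact} again gives every radius $r<1$. Our arguments say nothing about separable spaces that fail the bounded compact approximation property.

\end{document}
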